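\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage[colorlinks, linkcolor=red, citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{conj}[lem]{Conjecture}
\newtheorem{observation}[lem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\covol}{\mathrm{covol}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\house}[1]{|{#1}|_\infty}

\begin{document}

\title{A Lower Bound for the Number of Number Fields with Symmetric Galois Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
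We prove that for any $n\ge 400$ and $\varepsilon>0$ there are
$\gg X^{\frac12+\frac3{2(n-1)}-\varepsilon}$ number fields of degree $n$ with Galois group $S_n$
and absolute discriminant at most $X$. For every $n\ge 7$ the same bound holds along a sequence
$X\to\infty$. This improves the exponent $\frac12+\frac1{n-1}$ of Bhargava, Shankar and Wang.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $n$, with ring of integers $\OO_K$ and discriminant $D_K$. We
call $K$ an \emph{$S_n$-field} if its Galois closure has Galois group $S_n$ over $\Q$. By Hermite's
theorem the number $N_n(X)$ of isomorphism classes of $S_n$-fields with $|D_K|\le X$ is finite. Its
expected growth is a case of Malle's conjecture \cite{Mal02}, and Bhargava \cite{Bha07} has
predicted the leading constant.

\begin{conj}[Malle, Bhargava]\label{conj:mb}
For every $n\ge 2$ there is a constant $c_n>0$ such that $N_n(X)\sim c_nX$ as $X\to\infty$.
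\end{conj}

The conjecture is elementary for $n=2$. It was proved by Davenport and Heilbronn \cite{DH71} for
$n=3$ and by Bhargava \cite{Bha05,Bha10} for $n=4,5$. For $n\ge 6$ only upper and lower bounds are
available. For the upper bounds see \cite{Sch95,EV06,Cou20,LT22}.

Lower bounds are obtained by writing down many polynomials and showing that they define many
different fields. In this way Ellenberg and Venkatesh \cite{EV06} obtained the exponent
$\frac12+\frac1{n^2}$. Bhargava, Shankar and Wang raised it to $\frac12+\frac1n$ by sieving monic
polynomials for squarefree discriminant \cite{BSW22}, and to $\frac12+\frac1{n-1}$ by doing the same
for binary forms \cite{BSW25}. Patil \cite{Pat24} proposed using forms whose discriminant has a
square factor, since these give rings of smaller discriminant, and obtained a further small gain.
These are the best results known to us, and the last three exponents are all of the shape
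$\frac12+\frac1n+O(n^{-2})$. Our main result increases the coefficient of $\frac1n$.

\begin{thm}\label{thm:main}
Let $n\ge 400$ and $\varepsilon>0$. Then for all sufficiently large $X$ we have
$$N_n(X)\ge X^{\frac12+\frac3{2(n-1)}-\varepsilon}.$$
The same bound holds if only fields of a prescribed signature are counted.
\end{thm}

We construct the fields from polynomials
\begin{equation}\label{eq:f}
f=x^n+a_2x^{n-2}+\cdots+a_n\in\Z[x]
\end{equation}
with roots of size $O(Y)$. There are about $Y^A$ of them, where
$$A=2+3+\cdots+n=\frac{(n-1)(n+2)}2.$$
A factor $m^2$ of $\Disc(f)$ is removed from the field discriminant by the congruences
\begin{equation}\label{eq:node}
f(r)\equiv 0\pmod{m^2},\qquad f'(r)\equiv 0\pmod m .
\end{equation}
This is the weak divisibility of \cite{BSW22,Pat24}. For a fixed pair $(m,r)$ it defines a coset of
a lattice of index $m^3$, so one may hope to take $m$ almost as large as $Y^{A/3}$. For large $n$
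such a modulus far exceeds every coefficient of $f$. We reach it by letting $m$ be a product of many
primes and choosing $r$ modulo one prime at a time, in such a way that the lattice keeps a basis of
short vectors. This is done in section \ref{sec:index} and gives the following statement.

\begin{prop}\label{prop:index}
Let $n\ge 6$, $1\le\mu<A/3$ and $\varepsilon>0$, and fix a signature of degree $n$. There is a
constant $C\ge1$ such that for all large $Y$ there are $\gg Y^{A-\mu-\varepsilon}$ irreducible
polynomials \eqref{eq:f} with the following properties, where $\theta$ is a root of $f$ and
$K=\Q(\theta)$.
\begin{enumerate}
\item[(i)] $K$ is an $S_n$-field of the given signature, and the largest absolute value of a root
of $f$ lies between $Y/C$ and $CY$.
\item[(ii)] $[\OO_K:\Z[\theta]]\ge Y^\mu$.
\item[(iii)] $\gcd(a_2,\ldots,a_n)\ll Y^\varepsilon$.
\end{enumerate}
\end{prop}

These polynomials form a very sparse set, and we are unable to sieve it for a squarefree value of
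$\Disc(f)/m^2$. We therefore have no control over $\OO_K$, and we need another way to see that the
fields are mostly distinct. We show that few polynomials define a field which contains a second,
independent small integer.

\begin{prop}\label{prop:pairs}
Let $n\ge 400$ and $Y\ge1$. Consider the pairs $(\alpha,\beta)$ of algebraic integers lying in a
common $S_n$-field, such that $1,\alpha,\beta$ are linearly independent over $\Q$ and all conjugates
of $\alpha,\beta$ have absolute value at most $Y$. Then the minimal polynomial of $\alpha$ takes
$O(Y^{n^2/3})$ values.
\end{prop}

The proof is given in section \ref{sec:pairs}. It uses the method of Ellenberg and Venkatesh
\cite{EV06} of recovering a tuple of integers from traces of monomials, together with the Jacobian
and B\'ezout argument of Lemke Oliver and Thorne \cite{LT22}. In those works the tuple can be chosen
in general position. Here it is given, so we must also treat pairs lying on a curve of low degree.
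Theorem \ref{thm:main} is derived from the two propositions in section \ref{sec:fields}.

\begin{rem}
Theorem \ref{thm:main} falls well short of Conjecture \ref{conj:mb}, since our exponent still tends
to $\frac12$ as $n\to\infty$. The number $400$ enters only through Proposition \ref{prop:pairs}, and
we have not tried to optimize it.
\end{rem}

\begin{rem}
The congruences \eqref{eq:node} say that the curve $f=0$ on the arithmetic surface
$\mathrm{Spec}\,\Z[x]$ is singular at prescribed points. Proposition \ref{prop:index} is thus an
arithmetic counterpart of Severi's construction of plane curves with assigned nodes, each of which
imposes three linear conditions. In geometry the independence of such conditions is the subject of
the Alexander--Hirschowitz theorem \cite{AH95}, which we do not use.
\end{rem}

\subsection{Application to small degrees}

If fields of small discriminant are counted with a larger weight, then Proposition \ref{prop:pairs}
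is not needed and we obtain a result in every degree $n\ge 6$. Put $\gamma_6=\frac79$ and
$\gamma_n=\frac12+\frac3{2(n-1)}$ for $n\ge 7$.

\begin{thm}\label{thm:small}
Let $n\ge 6$ and $\varepsilon>0$. For all sufficiently large $X$ we have
\begin{equation}\label{eq:weighted}
\sum_{|D_K|\le X}|D_K|^{-1/2}\ge X^{\gamma_n-\frac12-\varepsilon},
\end{equation}
where the sum is over $S_n$-fields of any prescribed signature. Consequently
$N_n(X)\ge X^{\gamma_n-\varepsilon}$ for arbitrarily large values of $X$.
\end{thm}

For $n=6,7,8$ the exponents are $\frac79,\frac34,\frac57$. Those of \cite{BSW25}, which hold for all
large $X$, are $\frac7{10},\frac23,\frac9{14}$. Theorem \ref{thm:small} is also derived in section
\ref{sec:fields}.

\section{Small integers and the passage from polynomials to fields}\label{sec:fields}

Throughout the paper $Y$ is a large real number. Implied constants may depend on $n,\mu,\varepsilon$,
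but not on $Y$ or on the field. We use the following standard facts from the geometry of numbers
(see \cite{Cas59}). Let $\Lambda$ be a lattice in a Euclidean space of dimension $d$, with successive
minima $\lambda_1\le\cdots\le\lambda_d$. Then $\lambda_1\cdots\lambda_d\asymp\covol(\Lambda)$, and a
ball of radius $R$ contains $O\left(\prod_i\max(1,R/\lambda_i)\right)$ points of $\Lambda$. If
$R/\lambda_d$ is large enough in terms of $d$, then the ball contains $\asymp R^d/\covol(\Lambda)$
points of each coset of $\Lambda$.

For $\alpha\in K$ we write $\house\alpha$ for the largest absolute value of a conjugate of $\alpha$.
For a $\Q$-subspace $V\subset K$ we write $V^j$ for the span of the products of $j$ elements of $V$,
with $V^0=\Q$.

\begin{lem}\label{lem:growth}
Let $K$ be an $S_n$-field and let $V\subset K$ be a subspace with $1\in V$ and $\dim V\ge3$. Then
$$\sum_{j\ge0}(n-\dim V^j)\le\lfloor n^2/4\rfloor.$$
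\end{lem}

\begin{proof}
The linear Kneser theorem of Hou, Leung and Xiang \cite{HLX02} states that nonzero subspaces
$U,V\subset K$ satisfy $\dim UV\ge\dim U+\dim V-[F:\Q]$, where $F$ is the subfield
$\{a\in K:aUV\subset UV\}$. The only subfields of an $S_n$-field are $\Q$ and $K$, so
$\dim UV\ge\min(n,\dim U+\dim V-1)$. By induction $\dim V^j\ge\min(n,2j+1)$. Hence the sum is at most
$\sum_{j\ge0}\max(0,n-1-2j)=\lfloor n^2/4\rfloor$.
\end{proof}

\begin{definition}
Let $C$ be the constant of Proposition \ref{prop:index}. An element $\alpha\in\OO_K$ is \emph{small}
if it has trace zero and $\house\alpha\le CY$. We denote by $\nu(K)$ the number of small elements of
$K$ and by $s(K)$ the dimension of their $\Q$-span.
\end{definition}

A root of a polynomial from Proposition \ref{prop:index} is small. Therefore at most $\nu(K)$ of
these polynomials define a given field $K$.

\begin{lem}\label{lem:mult}
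Let $K$ be defined by one of the polynomials of Proposition \ref{prop:index}.
\begin{enumerate}
\item[(i)] If $s(K)=1$ then $\nu(K)\ll Y^\varepsilon$.
\item[(ii)] If $s(K)\ge2$ then $\nu(K)\ll Y^{\lfloor n^2/4\rfloor}|D_K|^{-1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf (i).} Let $\theta$ be a root of the polynomial and write $\OO_K\cap\Q\theta=\Z\theta_1$ and
$\theta=c\theta_1$. Then $c$ divides all the $a_i$, so $|c|\ll Y^\varepsilon$ and
$\house{\theta_1}\gg Y^{1-\varepsilon}$. Every small element is an integer multiple of $\theta_1$,
and the bound follows.

{\bf (ii).} Put $s=s(K)$. Let $\alpha_1,\ldots,\alpha_s$ attain the first $s$ successive minima of the
lattice of integers of trace zero. Then $\house{\alpha_i}\ll Y$ and
$\nu(K)\ll Y^s/\prod_i\house{\alpha_i}$. Let $V$ be the span of $1,\alpha_1,\ldots,\alpha_s$. Extend
these elements successively to bases of $V^2,V^3,\ldots$ by adding monomials in the $\alpha_i$. This
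gives a $\Q$-basis of $K$ made of monomials, whose degrees add up to $\sum_{j\ge0}(n-\dim V^j)$.
Since the basis lies in $\OO_K$, Hadamard's inequality and Lemma \ref{lem:growth} give
$$|D_K|^{1/2}\ll Y^{\lfloor n^2/4\rfloor-s}\prod_i\house{\alpha_i}.$$
Multiplying the two estimates proves (ii).
\end{proof}

For the polynomials of Proposition \ref{prop:index} we have $|\Disc(f)|\ll Y^{n(n-1)}$ and
$\Disc(f)=[\OO_K:\Z[\theta]]^2D_K$. Hence, for a suitable constant $C_1$, their fields satisfy
\begin{equation}\label{eq:X}
|D_K|\le X,\qquad\text{where }X=C_1Y^{n(n-1)-2\mu}.
\end{equation}
Given a large $X$, we define $Y$ by this equation. Note that $n(n-1)-\frac{2A}3=\frac23(n-1)^2$, so
\begin{equation}\label{eq:limit}
\lim_{\mu\to A/3}\frac{A-\mu}{n(n-1)-2\mu}=\frac{n+2}{2(n-1)}=\frac12+\frac3{2(n-1)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:index} with $\varepsilon<1$. Suppose that one of the polynomials has
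$s(K)\ge2$. Then there is a small $\beta\in K$ not proportional to its root $\theta$, and
$1,\theta,\beta$ are linearly independent because $\theta$ and $\beta$ have trace zero. By
Proposition \ref{prop:pairs}, applied with $CY$ in place of $Y$, this happens for $O(Y^{n^2/3})$
polynomials. These are negligible, because
$$A-\mu-\varepsilon>\frac{2A}3-1=\frac{n^2+n-5}3>\frac{n^2}3.$$
By Lemma \ref{lem:mult}(i) the remaining polynomials define $\gg Y^{A-\mu-2\varepsilon}$ distinct
fields, all of which satisfy \eqref{eq:X}. Taking $\mu$ close to $A/3$ and $\varepsilon$ small, we
obtain the theorem from \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
If $n\ge7$, let $\mu$ be any number with $1\le\mu<A/3$. If $n=6$, let $\mu=6$, which is less than
$A/3=20/3$. In both cases
$$2\lfloor n^2/4\rfloor\le n(n-1)-2\mu.$$
Indeed, for $n=6$ both sides equal $18$, and for $n\ge7$ we have $\lfloor n^2/4\rfloor\le(n-1)^2/3$.
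Lemma \ref{lem:mult} and \eqref{eq:X} now give $\nu(K)\ll Y^\varepsilon(X/|D_K|)^{1/2}$ for every field
arising from Proposition \ref{prop:index}. Summing over these fields, we get
$$X^{1/2}\sum_{|D_K|\le X}|D_K|^{-1/2}\gg Y^{A-\mu-2\varepsilon}.$$
For $n\ge7$ this implies \eqref{eq:weighted} by \eqref{eq:limit}. For $n=6$ it does so because
$A-\mu=14$ and $X\asymp Y^{18}$. Finally, a bound $N_n(X)\ll X^\gamma$ with $\frac12<\gamma<\gamma_n$
would contradict \eqref{eq:weighted} by partial summation. This gives the last assertion.
\end{proof}

\section{Polynomials with large index: proof of Proposition \ref{prop:index}}\label{sec:index}

\subsection{The lattices}

Put $d=n-1$. Let $E$ be the lattice of rank $d$ consisting of the polynomials
$g=a_2x^{n-2}+\cdots+a_n\in\Z[x]$, with the Euclidean norm
$$\|g\|^2=\sum_{i=2}^n(a_i/Y^i)^2.$$
Its covolume is $Y^{-A}$, and its successive minima are $Y^{-n},Y^{-(n-1)},\ldots,Y^{-2}$. For
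squarefree $m$ and $r\in\Z$ put
$$\Lambda(m,r)=\{g\in E:\ m^2\mid g(r),\ m\mid g'(r)\}.$$
By Taylor's formula this lattice depends only on $r$ modulo $m$, and so does the condition
\eqref{eq:node}. Since $1,x\in E$, the map $g\mapsto(g(r),g'(r))$ from $E$ to $\Z^2$ is surjective.
Hence $\Lambda(m,r)$ has index $m^3$ in $E$, and the $g\in E$ for which $f=x^n+g$ satisfies
\eqref{eq:node} form a coset of it.

\begin{observation}\label{obs:index}
If $f$ is monic and irreducible with root $\theta$ and satisfies \eqref{eq:node} with $m$ squarefree,
then $m$ divides $[\OO_K:\Z[\theta]]$.
\end{observation}

\begin{proof}
For a prime $p\mid m$ we have $f\in(p,x-r)^2$. So the local ring of $\Z[\theta]$ at $(p,\theta-r)$ has
a two-dimensional cotangent space and is not a discrete valuation ring. Thus $\Z[\theta]$ is not
maximal at $p$.
\end{proof}

\subsection{Adding one prime}

\begin{lem}\label{lem:step}
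Let $p>n$ be a prime and let $\Lambda\subset E$ be a sublattice of finite index prime to $p$, with
successive minima $\lambda_i$. For all but at most $3n$ residues $r$ modulo $p$ we have $p\nmid r$,
and the successive minima $\lambda_i'$ of $\Lambda'=\Lambda\cap\Lambda(p,r)$ satisfy
$$\lambda_1'\ge\min(p^2\lambda_1,\lambda_2),\qquad
\lambda_2'\le p^2\lambda_1+p\lambda_2,\qquad
\lambda_d'\le\lambda_d+2p^2\lambda_2.$$
\end{lem}

\begin{proof}
Choose linearly independent $b_1,\ldots,b_d\in\Lambda$ with $\|b_i\|=\lambda_i$. In a Euclidean lattice
of rank two, vectors attaining the successive minima form a basis. Hence $b_1,b_2$ span a primitive
sublattice of $\Lambda$, and they are linearly independent in $\Lambda/p\Lambda=E/pE$. Their Wronskian
$W=b_1b_2'-b_1'b_2$ is nonzero modulo $p$, since otherwise $b_2/b_1$ would be a nonconstant rational
function of $x^p$ of degree less than $p$ in $x$. We exclude the roots of $xb_1W$ modulo $p$, of which
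there are at most $3n$.

Since $p\nmid b_1(r)$, a vector of $\Lambda'$ proportional to $b_1$ is a multiple of $p^2b_1$. Every
other vector of $\Lambda'$ has norm at least $\lambda_2$. This gives the first inequality.

Choose $0\le c<p$ with $b_2(r)\equiv cb_1(r)\pmod p$. The vectors $p^2b_1$ and $p(b_2-cb_1)$ lie in
$\Lambda'$, which gives the second inequality.

Since $p\nmid W(r)$, the vectors $(b_1(r),b_1'(r))$ and $(b_2(r),b_2'(r))$ generate $(\Z/p^2\Z)^2$. So
for each $i\ge3$ there are integers $0\le u_i,v_i<p^2$ with $b_i-u_ib_1-v_ib_2\in\Lambda'$. Together
with $p^2b_1$ and $p^2b_2$ these are $d$ independent vectors of $\Lambda'$, which gives the third
inequality.
\end{proof}

\subsection{Adding many primes}

Put $\eta=A-3\mu>0$. Fix an integer $k$ so large that $P=Y^{\mu/k}$ satisfies $P^{2d+2}\le Y^{\eta/2}$.

\begin{lem}\label{lem:many}
There are $\gg Y^{2\mu}(\log Y)^{-k}$ pairs $(m,\,r\bmod m)$ such that $m$ is a product of $k$ distinct
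primes in $(P,2P]$, $\gcd(r,m)=1$ and
$$\lambda_d(\Lambda(m,r))\ll Y^{-2}+Y^{-\eta/(2d)}.$$
\end{lem}

\begin{proof}
There are $\gg(P/\log P)^k$ choices of primes $P<p_1<\cdots<p_k\le2P$. For each choice start from
$\Lambda_0=E$ and put $\Lambda_j=\Lambda_{j-1}\cap\Lambda(p_j,r_j)$, where $r_j$ is any residue allowed
by Lemma \ref{lem:step} for $\Lambda_{j-1}$. By the Chinese remainder theorem this gives $\gg P^k$
residues $r$ modulo $m=p_1\cdots p_k$, with $\Lambda_k=\Lambda(m,r)$. It remains to bound
$\lambda_d(\Lambda_k)$.

Let $\rho_j=\lambda_2(\Lambda_j)/\lambda_1(\Lambda_j)\ge1$, so that $\rho_0=Y$. With $p=p_j$ and
$\rho=\rho_{j-1}$, the first two inequalities of Lemma \ref{lem:step} give
$$\rho_j\le\frac{p^2+p\rho}{\min(p^2,\rho)}\le2\max(p^2,\rho/p).$$
As $k$ is fixed, it follows that $\rho_j\ll P^2+YP^{-j}$ for $0\le j\le k$. We also have
$$\lambda_2(\Lambda_j)^d/\rho_j=\lambda_1(\Lambda_j)\lambda_2(\Lambda_j)^{d-1}
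\ll\covol(\Lambda_j)\ll P^{3j}Y^{-A}.$$
Using $P^j\le Y^\mu$ and $\mu\ge1$, we get
$$\lambda_2(\Lambda_j)^d\ll P^2Y^{3\mu-A}+Y^{1+2\mu-A}\ll P^2Y^{-\eta}.$$
By the choice of $k$ this implies $P^2\lambda_2(\Lambda_j)\ll Y^{-\eta/(2d)}$. Now apply the third
inequality of Lemma \ref{lem:step} $k$ times, starting from $\lambda_d(E)=Y^{-2}$.
\end{proof}

\subsection{Counting the polynomials}

Fix a monic $F\in\R[x]$ of degree $n$ with no $x^{n-1}$ term, having $n$ distinct roots and the given
signature. Put $g_0=Y^nF(x/Y)-x^n\in E\otimes\R$. By continuity of roots there are constants
$\delta>0$ and $C\ge1$ with the following property. If $\|g-g_0\|\le\delta$, then $x^n+g$ has the
given signature, and the largest absolute value of its roots lies between $Y/C$ and $CY$.

Fix also three distinct primes $\ell_1,\ell_2,\ell_3>n$, and modulo these primes fix monic squarefree
polynomials of degree $n$ with factorization types $(n)$, $(n-1,1)$ and $(2,1,\ldots,1)$
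respectively. After translating $x$ we may assume that they have no $x^{n-1}$ term. A monic
$f\in\Z[x]$ with these reductions is irreducible, and its Galois group contains an $(n-1)$-cycle and
a transposition. The group is therefore $S_n$. Put $Q=\ell_1\ell_2\ell_3$.

Let $(m,r)$ be a pair from Lemma \ref{lem:many} and write $\Lambda=\Lambda(m,r)$. For large $Y$ we have
$\gcd(m,Q)=1$. So the $g\in E$ for which $f=x^n+g$ satisfies \eqref{eq:node} and has the three chosen
reductions form a coset $\mathcal C$ of $Q\Lambda$. Since $\lambda_d(\Lambda)\to0$ uniformly as
$Y\to\infty$, we have
\begin{equation}\label{eq:ball}
\#\{g\in\mathcal C:\|g-g_0\|\le\delta/2\}\asymp\covol(\Lambda)^{-1}\asymp Y^{A-3\mu}.
\end{equation}
Every $g\in\mathcal C$ with $\|g-g_0\|\le\delta$ gives a polynomial with properties (i) and (ii), the
latter by Observation \ref{obs:index}.

To obtain (iii), write $\cont(g)$ for the greatest common divisor of the coefficients of $g$. For
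$g\in\mathcal C$ it is coprime to $mQ$. Indeed, $f\not\equiv x^n$ modulo a prime dividing $m$, because
$r$ is a nonzero root there, and $f\not\equiv x^n$ modulo $\ell_i$, because $f$ is squarefree there.
Let $b$ be $Q$ times a shortest nonzero vector of $\Lambda$. Every prime factor $p$ of $\cont(b)$
divides $mQ$, since otherwise $b/(pQ)$ would be a shorter vector of $\Lambda$.

The line $\R b$ contains $O(1/\lambda_1(\Lambda))$ of the points counted in \eqref{eq:ball}. This is a
negligible proportion, since $\covol(\Lambda)\ll\lambda_1(\Lambda)\lambda_d(\Lambda)^{d-1}$. Let $g$ be
any of the other points. Then the coefficient vectors of $g$ and $b$ have a nonzero $2\times2$ minor
$\Delta$, and $|\Delta|\ll Y^{2n}$. Fix an integer $L\ge2n/\varepsilon$ and put $c_t=\cont(g+tb)$ for
$0\le t<L$. Each $c_t$ divides $\Delta$. For $t\ne u$ the number $\gcd(c_t,c_u)$ divides
$(t-u)\cont(b)$ and is coprime to $\cont(b)$, so it is less than $L$. Hence
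$$c_0c_1\cdots c_{L-1}\ll\mathrm{lcm}(c_0,\ldots,c_{L-1})\le|\Delta|\ll Y^{2n},$$
and some $c_t$ is $O(Y^\varepsilon)$. For large $Y$ the corresponding point $g+tb\in\mathcal C$ is within
distance $\delta$ of $g_0$, and it arises in this way from at most $L$ points $g$. Thus each pair
$(m,r)$ gives $\gg Y^{A-3\mu}$ polynomials with properties (i)--(iii).

Finally, a given $f$ arises from only $O(1)$ pairs. Indeed, $m$ divides the nonzero integer
$\Disc(f)\ll Y^{n(n-1)}$, which has $O(1)$ prime factors larger than $P$, and $r$ is a root of $f$
modulo each of the $k$ prime factors of $m$. The number of distinct polynomials is therefore
$\gg Y^{A-\mu}(\log Y)^{-k}$, and Proposition \ref{prop:index} follows. \qed

\section{Fields with two small integers: proof of Proposition \ref{prop:pairs}}\label{sec:pairs}

In this section $n\ge400$, and $(\alpha,\beta)$ is a pair as in Proposition \ref{prop:pairs}, lying in
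the $S_n$-field $K$. Then $K=\Q(\alpha)$, so the conjugates $z_1,\ldots,z_n\in\CC^2$ of
$(\alpha,\beta)$ are distinct. The point $z=(z_1,\ldots,z_n)\in\CC^{2n}$ determines the minimal
polynomial of $\alpha$, so it is enough to count these points. For $H\in\CC[x,y]$ define a polynomial
function on $\CC^{2n}$ by
$$T_H(w_1,\ldots,w_n)=H(w_1)+\cdots+H(w_n).$$
If $H$ is a monomial of degree $j$, then $T_H(z)$ is the trace of an algebraic integer and has
absolute value at most $nY^j$. It therefore takes $O(Y^j)$ values. We will use B\'ezout's theorem in
the following form: the number of isolated solutions of a system of polynomial equations in an affine
space is at most the product of their degrees \cite[Example 8.3.1]{Ful98}.

\subsection{The curve through the conjugates}

Let $G\in\Q[x,y]$ be a nonzero polynomial of least degree $e$ with $G(\alpha,\beta)=0$. By hypothesis
$e\ge2$. The monomials in $\alpha,\beta$ of degree less than $e$ are linearly independent, so
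$e(e+1)/2\le n$ and $e\le\sqrt{2n}$. Put
$$\tau=\lfloor n/e\rfloor+e-2.$$

\begin{lem}\label{lem:curve}
\begin{enumerate}
\item[(i)] $G$ is absolutely irreducible, and its gradient does not vanish at any $z_i$.
\item[(ii)] Polynomials of degree at most $\tau$ take arbitrary values at $z_1,\ldots,z_n$.
\item[(iii)] The differentials $dT_H$ at $z$ with $\deg H\le\tau+1$ span a space of dimension at
least $n$. Those with $\deg H\le2\tau+1$ span the whole cotangent space of $\CC^{2n}$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf (i).} By the minimality of $e$, the polynomial $G$ is irreducible over $\Q$, and a nonzero partial
derivative of $G$ vanishes at no $z_i$. So $(\alpha,\beta)$ lies on a unique geometric component of the
curve $G=0$, and the field of definition of this component is a subfield of $K$. If it were $K$, the
curve would have $n>e$ components. It is therefore $\Q$, and $G$ is absolutely irreducible.

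{\bf (ii).} Let $\Gamma\subset\mathbb P^2_\CC$ be the closure of the curve $G=0$. It is integral, its
dualizing sheaf is $\OO_\Gamma(e-3)$, and $Z=z_1+\cdots+z_n$ is a Cartier divisor on it by (i). The
line bundle $\OO_\Gamma(e-3-\tau)(Z)$ has degree $n-e(\lfloor n/e\rfloor+1)<0$. By Serre duality
$H^1(\Gamma,\OO_\Gamma(\tau)(-Z))=0$, so sections of $\OO_\Gamma(\tau)$ take arbitrary values on $Z$.
Every such section is the restriction of a form of degree $\tau$ on $\mathbb P^2$.

{\bf (iii).} The differential $dT_H$ is the vector of gradients of $H$ at $z_1,\ldots,z_n$. Every
polynomial of degree at most $\tau$ is $H_x$ for some $H$ of degree at most $\tau+1$, so the first
claim follows from (ii). For the second, choose $L_i$ of degree at most $\tau$ which is $1$ at $z_i$
and $0$ at the other points. If $\ell$ is a polynomial of degree one vanishing at $z_i$, then
$L_i^2\ell$ has the same gradient as $\ell$ at $z_i$ and has zero gradient at the other points.
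\end{proof}

There are $O(1)$ values of $e$, so we may count the points $z$ for each value separately.

\subsection{The case $e\ge12$}

By Lemma \ref{lem:curve}(iii) we can choose $n$ monomials $H$ of degree at most $\tau+1$, and $n$ more
of degree at most $2\tau+1$, such that the $2n$ differentials $dT_H$ at $z$ are independent. Then $z$
is an isolated solution of the $2n$ equations $T_H(w)=T_H(z)$. There are $O(1)$ choices for the
monomials and $O(Y^{n(3\tau+2)})$ choices for the right hand sides. By B\'ezout's theorem there are
$O(Y^{n(3\tau+2)})$ points $z$.

We have $3\tau+2\le3n/e+3e-4$, which is a convex function of $e$. At $e=12$ it equals $n/4+32$, and at
$e=\sqrt{2n}$ it is less than $9\sqrt{n/2}$. Both numbers are at most $n/3$ for $n\ge400$. Hence
$n(3\tau+2)\le n^2/3$, as required.

\subsection{The case $2\le e\le11$}

For small $e$ the preceding count is too large. We reduce the number of traces needed by treating the
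curve as an additional unknown. Scale $G$ so that one of its coefficients is $1$. Let $\widetilde G$
range over the polynomials in $\CC[x,y]$ of degree at most $e$ in which this coefficient is $1$. They
form an affine space of dimension $N=e(e+3)/2$. The pair $(z,G)$ is a solution of the equations
\begin{equation}\label{eq:incidence}
\widetilde G(w_1)=\cdots=\widetilde G(w_n)=0
\end{equation}
in the unknowns $(w,\widetilde G)$. Its tangent space $\mathcal T$ consists of the $(\dot w,\dot G)$ with
$$\nabla G(z_i)\cdot\dot w_i+\dot G(z_i)=0\qquad(1\le i\le n).$$
By Lemma \ref{lem:curve}(i) we have $\dim\mathcal T=n+N$.

The projection $(\dot w,\dot G)\mapsto\dot w$ is injective on $\mathcal T$. Indeed, if $\dot w=0$ then
$\dot G$ vanishes at $n>e^2$ points of the irreducible curve $G=0$. So it is a scalar multiple of $G$,
and it is zero by our normalization. By Lemma \ref{lem:curve}(iii) it follows that the $dT_H$ with
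$\deg H\le2\tau+1$ span the dual of $\mathcal T$. We now show that most of a basis can be chosen in lower
degrees.

Let $V$ be the $\Q$-span of $1,\alpha,\beta$ and put $h(j)=\dim V^j$. This is also the dimension of the
space of vectors $(H(z_i))_i\in\CC^n$ with $\deg H\le j$. By Lemmas \ref{lem:growth} and
\ref{lem:curve}(ii),
\begin{equation}\label{eq:sigma}
\sigma:=\sum_{j\ge0}(n-h(j))\le\min(n^2/4,\ n\tau).
\end{equation}

\begin{lem}\label{lem:tangent}
There are $n-(e-1)^2$ monomials $H$, whose degrees add up to at most $\sigma$, such that the $dT_H$ are
linearly independent on $\mathcal T$.
\end{lem}

\begin{proof}
Let $\mathcal T_0\subset\mathcal T$ be the subspace $\dot G=0$. It consists of the vectors with
$\dot w_i=t_i\,(G_y(z_i),-G_x(z_i))$, where $t_i\in\CC$. On this subspace
$$dT_H=\sum_it_i\,(\partial H)(z_i),\qquad\text{where }\partial H=G_yH_x-G_xH_y.$$
Let $R=\CC[x,y]/(G)$, and let $R_j\subset R$ be the image of the polynomials of degree at most $j$. Then
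$\dim R_j-\dim R_{j-1}=\min(j+1,e)\le e$. The operator $\partial$ induces a nonzero derivation of $R$.
Since $R$ is the coordinate ring of an integral curve in characteristic zero, its kernel is $\CC$. It
maps $R_j$ into $R_{j+e-2}$, and so $\partial R_j$ has codimension at most $e(e-2)+1=(e-1)^2$ in
$R_{j+e-2}$.

Let $q(j)$ be the dimension of the span of the restrictions $dT_H|_{\mathcal T_0}$ with $\deg H\le j$.
Evaluating at the $z_i$, we obtain
$$q(j)\ge h(j+e-2)-(e-1)^2\ge h(j)-(e-1)^2.$$
Put $n'=n-(e-1)^2$. Go through the monomials in order of increasing degree, keeping each one whose
differential on $\mathcal T_0$ is independent of those already kept, until $n'$ have been kept. The number
of kept monomials of degree greater than $j$ is $\max(0,n'-q(j))\le n-h(j)$. Summing over $j\ge0$ shows
that their degrees add up to at most $\sigma$.
\end{proof}

We complete the differentials of Lemma \ref{lem:tangent} to a basis of the dual of $\mathcal T$. This takes
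$N+(e-1)^2\le\frac32e^2$ further monomials, each of degree at most $2\tau+1\le2n/e+2e$. The degrees of
all the chosen monomials add up to at most
$$B=\sigma+3en+3e^3.$$
The pair $(z,G)$ is an isolated solution of the system formed by \eqref{eq:incidence} and the
equations $T_H(w)=T_H(z)$ for these monomials. By \eqref{eq:sigma},
$$B\le\frac{n^2}4+12n+192\quad(2\le e\le4),\qquad
B\le\frac{n^2}5+42n+3993\quad(5\le e\le11).$$
Both bounds are at most $n^2/3$ for $n\ge400$. There are $O(1)$ choices for the normalized coefficient
and the monomials, and for each of them there are $O(Y^{n^2/3})$ choices for the values $T_H(z)$. By
B\'ezout's theorem there are $O(Y^{n^2/3})$ points $z$. This completes the proof of Proposition
\ref{prop:pairs}. \qed

\end{document}
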